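\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=27mm]{geometry}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\newcommand{\GG}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\TT}{\mathbf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\inv}{^{-1}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\cj}[2]{{}^{#1}#2}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Smooth representations of Kac--Moody groups]{Smooth representations of locally compact Kac--Moody groups and supercuspidal representations in equal characteristic}
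\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complete Kac--Moody group over $\mathbf F_q$, or a tamely ramified reductive group over $\mathbf F_q\lau t$, and let $p$ be the characteristic. The vectors of a smooth mod $p$ representation of $G$ that are fixed by a pro-$p$ Iwahori subgroup form a module over a Hecke algebra. We prove that every module arises in this way. Moreover, the simple modules classify the irreducible representations that carry a linear form invariant under a certain discrete subgroup. This gives explicit irreducible admissible supercuspidal representations, and shows that every connected reductive group over a local field of characteristic $p\geq 5$ has one. The proof rests on the Birkhoff decomposition coming from a twin building.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the representation theory of complete Kac--Moody groups over finite fields, in their defining characteristic. These locally compact groups are usually studied by analogy with simple algebraic groups over local fields. For instance, Caprace and Marquis \cite{CM} proved that each of their open subgroups has finite index in a parabolic subgroup. Their theorem describes the permutation representations with open stabilisers, and we shall consider the linear ones. Here the analogy is also useful in the other direction: the twin building of a Kac--Moody group answers questions that were open for algebraic groups.

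Let $k$ be a finite field of characteristic $p$ and put $F=k\lau t$. We consider groups $G$ of two kinds:
\begin{enumerate}
\item[(KM)] $G$ is a complete Kac--Moody group over $k$, as in \cite{CM};
\item[(Red)] $G=\GG(F)$, where $\GG$ is a connected reductive $F$-group that splits over a tamely ramified extension.
\end{enumerate}
Let $U$ be a \textbf{pro-$p$ Iwahori subgroup} of $G$. In the first case this is the closure of the group generated by the positive root groups. Let $C$ be a field of characteristic $p$. A $C$-linear representation $V$ of $G$ is \textbf{smooth} if every vector has an open stabiliser. It is \textbf{admissible} if, in addition, every open subgroup has a finite-dimensional space of fixed vectors. If $V$ is smooth and non-zero, then $V^U$ is a non-zero module over the \textbf{Hecke algebra} $\cH$ of $(G,U)$. One would like to know which modules occur, and how much they say about $V$.

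For reductive groups and complex coefficients, the corresponding question is settled by Borel's equivalence of categories \cite{Bor}. In characteristic $p$ such an equivalence holds for $\mathrm{GL}_2(\mathbf Q_p)$, but its direct analogue fails over other local fields \cite{Oll09}. Kohlhaase \cite{Koh} obtained an equivalence with coefficient systems on the building in place of representations. The main difficulty lies with the \textbf{supercuspidal} representations: the irreducible admissible representations that are not subquotients of a representation parabolically induced from an irreducible admissible representation of a proper Levi subgroup. All other irreducible admissible representations are classified in terms of these \cite{AHHV}. They are well understood essentially only for $\mathrm{GL}_2(\mathbf Q_p)$ and closely related groups \cite{Bre,BP}, and even their existence is not obvious. Herzig, Kozio\l{} and Vign\'eras \cite{HKV} proved existence over local fields of characteristic zero, using cocompact lattices. In characteristic $p$ such lattices exist only in type $A$ \cite{BH}. To our knowledge, existence was known there only in special cases, such as groups of rank one and $\mathrm{PGL}_n$ (see \cite{Pas,HKV}).

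Our main result is that every Hecke module occurs. Its statement involves a discrete subgroup $\Gamma<G$ opposite to $U$. For Kac--Moody groups and split reductive groups, $\Gamma$ is generated by the negative (affine) root groups. The general case is treated in Proposition~\ref{prop:tame}.

\begin{thmintro}\label{A}
Let $G$ be of type {\rm (KM)} or {\rm (Red)}. Every $\cH$-module is isomorphic to $V^U$ for some smooth representation $V$ of $G$.

Moreover, $V\mapsto V^U$ induces a bijection from the isomorphism classes of irreducible smooth representations having a non-zero $\Gamma$-invariant linear form onto the isomorphism classes of simple $\cH$-modules. Such a representation $V$ is admissible if and only if $V^U$ is finite-dimensional.
\end{thmintro}

The bijection comes from an equivalence of categories, stated in Theorem~\ref{thm:refined}. For reductive groups, the simple $\cH$-modules that correspond to supercuspidal representations are called \textbf{supersingular}. They were classified by Vign\'eras \cite{Vig17}.

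\begin{corintro}\label{B}
Let $G$ be of type {\rm (Red)} and let $C$ be algebraically closed. For every simple $\cH$-module $M$ there is an irreducible admissible representation $V$ of $G$ with $V^U\cong M$. It is supercuspidal if and only if $M$ is supersingular.
\end{corintro}

For $\mathrm{GL}_n(F)$, the simple supersingular modules of dimension $n$ are matched with the irreducible $n$-dimensional mod $p$ Galois representations by the numerical correspondence of \cite{Oll10}. Each of these modules is thus the whole space of invariants of a supercuspidal representation.

The representations in Theorem~\ref{A} are explicit spaces of functions. Here is the simplest example.

\begin{corintro}\label{C}
Let $\GG$ be a split, simply connected, almost simple group over $k$, and let $C$ be algebraically closed. The right translates of the characteristic function of
$$\GG(k[t\inv])\cdot\GG(k\pow t)\subseteq \GG(k\lau t)$$
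span an irreducible admissible supercuspidal representation of $\GG(k\lau t)$, whose space of $U$-fixed vectors has dimension one.
\end{corintro}

For the existence problem, tameness is needed only for the simple factors. Recall that the simply connected cover of the derived group of $\GG$ is a product of Weil restrictions $\mathrm{Res}_{F_i/F}\GG_i$, with each $\GG_i$ absolutely almost simple.

\begin{thmintro}\label{D}
Let $\GG$ be any connected reductive group over a local field $F$ of characteristic $p$, and let $C$ be algebraically closed of characteristic $p$. Assume that each $\GG_i$ splits over a tamely ramified extension of $F_i$, which is automatic if $p\geq5$. Then $\GG(F)$ has an irreducible admissible supercuspidal representation over $C$.
\end{thmintro}

In the Kac--Moody case, Theorem~\ref{A} can be combined with the description of open subgroups in \cite{CM}. Let $(W,S)$ be the Weyl group, and write $P_J$ for the standard parabolic subgroup of type $J\subseteq S$.

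\begin{corintro}\label{E}
Let $G$ be of type {\rm (KM)} and let $J\subseteq S$. The right translates of the characteristic function of $\Gamma P_J$ span an irreducible admissible representation of $G$. All its non-zero vectors have compact stabiliser if and only if $J$ is spherical.
\end{corintro}

The proof of Theorem~\ref{A} uses a second Hecke algebra, attached to the discrete group $\Gamma$. The space $C[\Gamma\backslash G/U]$ is free of rank one over each of the two algebras. This fact is familiar in characteristic zero: see Prasad \cite{Pra} for split groups over $k(t)$, and Bezrukavnikov--Yun \cite{BY} for a categorical version in the Kac--Moody setting. Its use to isolate an automorphic form on the projective line recalls the rigid automorphic forms of \cite{HNY}. What we add is the observation that it survives in characteristic $p$, where it computes the $U$-invariants of a smooth representation exactly. Since $U$ is pro-$p$, this is enough for both admissibility and irreducibility.

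We do not classify all irreducible admissible representations, and we do not claim that our construction is independent of the uniformiser $t$. The existence problem remains open here for wildly ramified simple groups, which occur only for $p=2,3$. The method does not apply to $p$-adic fields, whose buildings lack the required structure (compare \cite{MV}).

\section{Birkhoff systems}

In this section we isolate the group-theoretic structure that we need, and construct it for the groups of type (KM) and (Red). We write $\cj nA=nAn\inv$.

\subsection{Preliminaries on double cosets}

A \textbf{Birkhoff system} in a group $G$ is a quadruple $(\Lambda,N,U,\Gamma)$ of subgroups with $N\cup\Gamma\subseteq\Lambda$, together with a function $\ell\colon N\to\mathbf N$, satisfying the following conditions.
\begin{enumerate}
\item[(B1)] $N$ is a set of representatives for each of $U\backslash G/U$, $\ \Gamma\backslash G/U$ and $\Gamma\backslash\Lambda/\Gamma$.
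\item[(B2)] $\Gamma\cap U=1$, and for all $n\in N$ we have
$$U=(U\cap\cj n\Gamma)(U\cap\cj nU)\qquad\text{and}\qquad \Gamma=(\Gamma\cap\cj nU)(\Gamma\cap\cj n\Gamma).$$
\item[(B3)] For all $n\in N$, the sets $UnU\smallsetminus nU$ and $\Gamma n\Gamma\smallsetminus\Gamma n$ are contained in
$$\bigcup_{m\in N,\ \ell(m)<\ell(n)}\Gamma mU.$$
\end{enumerate}
A finite direct product of Birkhoff systems is again one, with the sum of the functions $\ell$.

\begin{lemma}\label{lem:unique}
Let $(\Lambda,N,U,\Gamma)$ be a Birkhoff system in $G$, and let $n\in N$.
\begin{enumerate}[\rm (i)]
\item The factorisations in {\rm (B2)} are unique.
\item Every element of $UnU$, $\Gamma nU$ or $\Gamma n\Gamma$ can be written uniquely as $anb$, with $(a,b)$ in $(U\cap\cj n\Gamma)\times U$, $(\Gamma\cap\cj n\Gamma)\times U$ or $(\Gamma\cap\cj nU)\times\Gamma$ respectively.
\item If $G$ is locally compact and $U$ is compact open, then $\Gamma$ is discrete and $\Gamma\backslash\Gamma n\Gamma$ is finite.
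\end{enumerate}
\end{lemma}

\begin{proof}
Taking inverses shows that (B2) also holds with the factors in reverse order. This gives the existence in (ii). All uniqueness statements follow from $\cj n\Gamma\cap\cj nU=1$.

In (iii), the group $\Gamma$ is discrete because $\Gamma\cap U=1$. Hence $\Gamma\cap\cj nU$ is finite, and so is $\Gamma n\Gamma/\Gamma$ by (ii). Apply this to $n\inv$ and take inverses.
\end{proof}

\subsection{Birkhoff systems and twin buildings}

Let $\Lambda$ be a group with a root group datum of type $(W,S)$, with torus $T$ (see \cite[Chapter~8]{AB}). Let $U_\pm$ be the subgroups generated by the positive and by the negative root groups. Let $N$ be the usual subgroup with $N/T=W$, and let $\ell$ be the length function of $W$, pulled back to $N$.

The group $\Lambda$ acts on a twin building $(\Delta_+,\Delta_-,\delta^*)$, with opposite fundamental chambers $c_\pm$ stabilised by $TU_\pm$. We shall use the following basic property of the codistance.
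\begin{itemize}
\item[$(*)$] On a panel of type $s$ in $\Delta_+$, the function $\delta^*(c_-,\cdot)$ takes two values $w$ and $ws$, with $\ell(ws)=\ell(w)+1$. The value $ws$ is taken exactly once.
\end{itemize}

\begin{lemma}\label{lem:rgd}
$(\Lambda,N,U_+,U_-)$ is a Birkhoff system in $\Lambda$.
\end{lemma}

\begin{proof}
Conditions (B1) and (B2) are the refined Bruhat and Birkhoff decompositions; see \cite[\S3]{KP} and \cite[Chapter~1]{Rem}. For $g\in U_-mU_+$, the codistance $\delta^*(c_-,gc_+)$ is the image of $m$ in $W$.

Let $n\in N$ have image $w$, and fix a reduced expression of $w$. Follow a gallery of that type from $c_+$ to some chamber $d$. The length of the codistance from $c_-$ starts at $0$. By $(*)$ it increases by at most one at each step, and at each step there is at most one chamber for which it does increase. Hence $\ell(\delta^*(c_-,d))\leq\ell(w)$, with equality for at most one $d$. Equality holds for $d=nc_+$.

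Let now $g\in U_+nU_+$. If $gc_+\neq nc_+$, we conclude that $g\in U_-mU_+$ with $\ell(m)<\ell(n)$. If $gc_+=nc_+$, then $g\in nhU_+$ for some $h\in T$, and $h=1$ by (B1). This proves the first half of (B3). For the second half, exchange the signs and apply the result to $g\inv$.
\end{proof}

\begin{lemma}\label{lem:compl}
Let $(\Lambda,N,U_+,\Gamma)$ be a Birkhoff system in $\Lambda$. Let $G\geq\Lambda$ and $U_+\leq U\leq G$. Assume that $G=\bigsqcup_{n\in N}U_+nU$ and that $UnU=U_+nU$ for all $n\in N$. Then $(\Lambda,N,U,\Gamma)$ is a Birkhoff system in $G$.
\end{lemma}

\begin{proof}
The hypotheses give $G=\Lambda U$ and $\Lambda\cap U=U_+$. Thus $\Lambda/U_+\to G/U$ is a $\Lambda$-equivariant bijection, under which the $U_+$-orbits become the $U$-orbits. Conditions (B1) and (B3) follow, and so do the assertions about $\Gamma$ in (B2). Finally, $UnU=U_+nU=(U_+\cap\cj n\Gamma)nU$ gives the factorisation of $U$.
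\end{proof}

\begin{prop}\label{prop:KM}
A group $G$ of type {\rm (KM)} has a Birkhoff system $(\Lambda,N,U,\Gamma)$, in which $\Lambda$ is the minimal Kac--Moody group, $U=\overline{U_+}$ and $\Gamma=U_-$.
\end{prop}

\begin{proof}
The group $U$ is pro-$p$ \cite[\S1.C]{RR}, and $T$ is finite of order prime to $p$. The chamber stabiliser $B=TU$ is compact open. Hence $U$ is open, and $\Lambda\cap U=TU_+\cap U=U_+$. By density we have $G=\Lambda U$ and $U=U_+(U\cap\cj nU)$. Lemmas~\ref{lem:rgd} and~\ref{lem:compl} now apply.
\end{proof}

We next consider a split connected reductive group $\HH$ over an arbitrary field $\kappa$, with a pinning $(\TT,\mathbf B,(x_a))$. The \textbf{affine root groups} of $\HH(\kappa\lau u)$ are the groups $x_a(\kappa u^m)$ with $m\in\mathbf Z$. Such a group is positive if $m>0$, or if $m=0$ and $a>0$; otherwise it is negative. We define four subgroups:
\begin{itemize}
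\item $N_\HH$ is the group of $\kappa[u,u\inv]$-points of the normaliser of $\TT$;
\item $\Lambda_\HH$ is generated by $N_\HH$ and the affine root groups;
\item $U_\HH$ is the preimage in $\HH(\kappa\pow u)$ of the unipotent radical of $\mathbf B(\kappa)$;
\item $\Gamma_\HH$ is generated by the negative affine root groups.
\end{itemize}

\begin{prop}\label{prop:split}
$(\Lambda_\HH,N_\HH,U_\HH,\Gamma_\HH)$ is a Birkhoff system in $\HH(\kappa\lau u)$.
\end{prop}

\begin{proof}
The affine root groups and $\TT(\kappa)$ form a root group datum in the group $\Lambda_0$ that they generate \cite[Chapter~I]{Abr}. The group $N_\HH$ permutes the affine root groups. Let $\Omega$ be its subgroup preserving the set of positive ones. Then $\Omega\cap\Lambda_0=\TT(\kappa)$, $N_\HH=(N_\HH\cap\Lambda_0)\Omega$ and $\Lambda_\HH=\Lambda_0\Omega$.

Since $\Omega$ normalises $U_+$ and $U_-$, the system of Lemma~\ref{lem:rgd} extends from $\Lambda_0$ to $\Lambda_\HH$, with $\ell(n\omega)=\ell(n)$ for $\omega\in\Omega$. The hypotheses of Lemma~\ref{lem:compl} are given by the Iwahori--Matsumoto decomposition \cite{IM}.
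\end{proof}

\subsection{Birkhoff systems and fixed points}

\begin{lemma}\label{lem:descent}
Let $(\Lambda,N,U,\Gamma)$ be a Birkhoff system in $G$, and let $\theta$ be an automorphism of $G$ stabilising each of the four subgroups. Then $(\Lambda^\theta,N^\theta,U^\theta,\Gamma^\theta)$, with the restriction of $\ell$, is a Birkhoff system in the fixed-point group $G^\theta$.
\end{lemma}

\begin{proof}
Suppose that a $\theta$-fixed element lies in $UnU$, $\Gamma nU$ or $\Gamma n\Gamma$. Then $\theta(n)=n$ by (B1), and its factors in Lemma~\ref{lem:unique}(ii) are fixed by uniqueness. This proves (B1). Similarly, (B2) follows from Lemma~\ref{lem:unique}(i).

Let $n\in N^\theta$ and $g\in U^\theta nU^\theta\smallsetminus nU^\theta$. Then $g\notin nU$, so $g\in\Gamma mU$ with $\ell(m)<\ell(n)$. As we have just seen, $m\in N^\theta$ and $g\in\Gamma^\theta mU^\theta$. The second half of (B3) is proved in the same way.
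\end{proof}

\subsection{On tamely ramified groups}

We now apply Lemma~\ref{lem:descent} twice, first to the tame inertia and then to a Frobenius. The way in which the group is spread out over $k[t,t\inv]$ is standard; compare \cite{PZ}.

\begin{prop}\label{prop:tame}
A group $G=\GG(F)$ of type {\rm (Red)} has a Birkhoff system $(\Lambda,N,U,\Gamma)$ in which $U$ is a pro-$p$ Iwahori subgroup.
\end{prop}

\begin{proof}
Let $\breve F=\bar k\lau t$, and let $\sigma$ be its Frobenius automorphism over $F$. Choose $e$ prime to $p$ such that $\GG$ splits over $\breve E=\bar k\lau u$, where $u^e=t$. Extend $\sigma$ by $\sigma(u)=u$, and let $\gamma$ generate $\mathrm{Gal}(\breve E/\breve F)$.

\medskip
We first treat the quasi-split inner form $\GG^*$ of $\GG$. It is obtained from the split form $\HH$ by letting $\gamma$ and $\sigma$ act through automorphisms of the pinning. The resulting semilinear actions on $\HH(\breve E)$ stabilise the four subgroups of Proposition~\ref{prop:split}. By Lemma~\ref{lem:descent}, we obtain a $\sigma$-stable Birkhoff system $(\breve\Lambda,\breve N,\breve U,\breve\Gamma)$ in
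$$\breve G=\HH(\breve E)^\gamma=\GG^*(\breve F).$$
The same construction applies to the adjoint group, and we indicate it by the subscript $\ad$.

Let $x$ be a point of the standard alcove of $\HH(\breve E)$ fixed by $\gamma$ and $\sigma$. Then $U_\HH$ is the Moy--Prasad subgroup $\HH(\breve E)_{x,0+}$. By tame descent \cite[Chapter~12]{KaP}, the point $x$ belongs to the building of $\breve G$, and $\breve U=\breve G_{x,0+}$. The walls of that building are traces of walls over $\breve E$, so $x$ lies in an alcove $\mathfrak a$. This alcove is $\sigma$-stable, and $\breve U$ is the pro-unipotent radical of its Iwahori subgroup.

\medskip
Since $\GG$ becomes quasi-split over $\breve F$, there is $b\in\breve G_\ad$ such that $G$ is the fixed-point group of $\Ad(b)\circ\sigma$ in $\breve G$. We may replace $b$ by $hb\sigma(h)\inv$ for any $h\in\breve G_\ad$. The Frobenius $\Ad(b)\circ\sigma$ stabilises some alcove, because $\GG$ is residually quasi-split \cite[\S1.10]{Tits}. We may therefore assume that $b$ stabilises $\mathfrak a$. By (B1) we then have $b=vn$, where $v\in\breve U_\ad$ and where $n\in\breve N_\ad$ stabilises $\mathfrak a$.

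Put $\theta=\Ad(n)\circ\sigma$. Consider the Moy--Prasad filtration of $\breve U_\ad$ at a $\theta$-fixed point of $\mathfrak a$. Its successive quotients are finite-dimensional $\bar k$-vector spaces, on which $\theta$ is a semilinear bijection. Lang's theorem and successive approximation give $h\in\breve U_\ad$ with $v=h\inv\theta(h)$. Then $hb\sigma(h)\inv=n$. Thus we may assume that $G=\breve G^\theta$.

\medskip
It remains to check that $\Ad(n)$ stabilises the system in $\breve G$. It stabilises $\breve U$ because $n\mathfrak a=\mathfrak a$. It stabilises $\Lambda_\HH$ and $N_\HH$ and commutes with $\gamma$, so it stabilises $\breve\Lambda$ and $\breve N$.

As for $\breve\Gamma$, the automorphism $\Ad(n)$ of $\HH(\breve E)$ is the product of the conjugation by an element of $N_\HH$ and of an automorphism stabilising both $U_\HH$ and $\Gamma_\HH$. We therefore have a unique factorisation
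$$\Gamma_\HH=(\Gamma_\HH\cap\cj nU_\HH)(\Gamma_\HH\cap\cj n\Gamma_\HH).$$
Taking $\gamma$-fixed points gives $\breve\Gamma=(\breve\Gamma\cap\cj n{\breve U})(\breve\Gamma\cap\cj n{\breve\Gamma})$. The first factor is $\breve\Gamma\cap\breve U=1$, so $\breve\Gamma\leq\cj n{\breve\Gamma}$. The same argument for $n\inv$ gives equality.

Lemma~\ref{lem:descent} now provides a Birkhoff system in $G$. Its subgroup $U=\breve U^\theta$ is the pro-$p$ Iwahori subgroup attached to the $\theta$-stable alcove $\mathfrak a$.
\end{proof}

\section{Smooth representations and Hecke modules}

Unless otherwise stated, $G$ is now a locally compact group with a Birkhoff system $(\Lambda,N,U,\Gamma)$ in which $U$ is an open pro-$p$ subgroup, and $C$ is a field of characteristic $p$.

\subsection{On Hecke algebras}

Let $X=C[G/U]$. The Hecke algebra $\cH$ is the algebra of $G$-endomorphisms of $X$, acting on the right. For $g\in G$, let $T_g\in\cH$ be defined by
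$$[hU]\,T_g=\sum_{xU\subseteq UgU}[hxU].$$
The elements $T_n$ with $n\in N$ form a basis of $\cH$. If $V$ is a smooth representation, then $V^U=\Hom_G(X,V)$ is a left $\cH$-module, with $T_gv=\sum_{xU\subseteq UgU}xv$.

Similarly, let $\cH^-$ be the algebra of endomorphisms of the right $\Lambda$-module $C[\Gamma\backslash\Lambda]$, acting on the left. It also acts on
$$Y=C[\Gamma\backslash G]=C[\Gamma\backslash\Lambda]\otimes_{C[\Lambda]}C[G],$$
and this action commutes with the right action of $G$. By (B1) and Lemma~\ref{lem:unique}(iii), the algebra $\cH^-$ has a basis $(T^-_n)_{n\in N}$ with
$$T_n^-[\Gamma g]=\sum_{\Gamma y\subseteq\Gamma n\Gamma}[\Gamma yg].$$

The characteristic of $C$ enters through the following well-known fact.

\begin{lemma}\label{lem:prop}
Let $V$ be a smooth representation of $U$. If $V\neq0$, then $V^U\neq0$. If $V^U$ is finite-dimensional, then so is $V^{U'}$ for every open subgroup $U'\leq U$.
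\end{lemma}

\begin{proof}
Every vector generates a finite-dimensional representation of a finite $p$-group, which gives the first assertion. For the second, we may assume that $U'$ is normal. The socle of the $C[U/U']$-module $V^{U'}$ is $V^U$. Hence $V^{U'}$ embeds in a sum of $\dim V^U$ copies of the injective module $C[U/U']$.
\end{proof}

\subsection{A refined version of Theorem~\ref{A}}

We call a smooth representation $V$ of $G$ \textbf{$\Gamma$-separated} if no non-zero subrepresentation is annihilated by all the $\Gamma$-invariant linear forms on $V$. An irreducible representation is $\Gamma$-separated exactly when it has a non-zero $\Gamma$-invariant linear form.

\begin{thm}\label{thm:refined}
Let $\mathcal C$ be the category of those smooth representations of $G$ that are $\Gamma$-separated and generated by their $U$-fixed vectors. Then $V\mapsto V^U$ is an equivalence from $\mathcal C$ to the category of all left $\cH$-modules.

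Moreover, an object $V$ of $\mathcal C$ is irreducible as a representation if and only if $V^U$ is simple. It is admissible if and only if $V^U$ is finite-dimensional.
\end{thm}

The proof has three steps. We first identify $\cH^-$ with $\cH$. We then attach to a module $M$ the space of $M$-valued functions on $\Gamma\backslash G$ on which $\cH^-$ acts through $M$, and show that its $U$-invariants are $M$ itself. Finally, we pass to the subrepresentation that these invariants generate.

\subsection{Proof of Theorem~\ref{thm:refined}: the bimodule}

Put
$$E=Y\otimes_{C[G]}X=C[\Gamma\backslash G/U].$$
This is an $(\cH^-,\cH)$-bimodule, and it is also the space of $U$-coinvariants of $Y$. Let $e=[\Gamma U]\in E$.

\begin{lemma}\label{lem:free}
The maps $\cH\to E$, $h\mapsto eh$, and $\cH^-\to E$, $h\mapsto he$, are bijective. The equation $he=e\,\iota(h)$ defines an algebra isomorphism $\iota\colon\cH^-\to\cH$.
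\end{lemma}

\begin{proof}
By (B1), the elements $[\Gamma nU]$ with $n\in N$ form a basis of $E$. We have
$$eT_n=\sum_{xU\subseteq UnU}[\Gamma xU]\qquad\text{and}\qquad T_n^-e=\sum_{\Gamma y\subseteq\Gamma n\Gamma}[\Gamma yU].$$
By (B3), each of these finite sums equals $[\Gamma nU]$ plus a combination of elements $[\Gamma mU]$ with $\ell(m)<\ell(n)$. Induction on $\ell$ shows that both families span $E$, and looking at the terms of largest length shows that both are linearly independent.

Thus $\iota$ is a linear bijection. It is multiplicative, since $hh'e=he\,\iota(h')=e\,\iota(h)\iota(h')$.
\end{proof}

From now on we identify left $\cH$-modules with left $\cH^-$-modules by means of $\iota$.

\subsection{Proof of Theorem~\ref{thm:refined}: computing the invariants}

Let $M$ be a left $\cH$-module. The group $G$ acts on $\Hom_{\cH^-}(Y,M)$ by $(gf)(y)=f(yg)$. Let $\Pi(M)$ be the subspace of smooth vectors. Concretely, $\Pi(M)$ consists of the functions $f\colon\Gamma\backslash G\to M$ that are invariant under right translation by some open subgroup and satisfy
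$$\sum_{\Gamma y\subseteq\Gamma n\Gamma}f(yg)=\iota(T_n^-)f(g)\qquad\text{for all }n\in N,\ g\in G.$$
The assignment $M\mapsto\Pi(M)$ is a functor, and it preserves inclusions.

\begin{lemma}\label{lem:inv}
The map $f\mapsto f(1)$ is a natural isomorphism of $\cH$-modules $\Pi(M)^U\to M$.
\end{lemma}

\begin{proof}
Since $E$ is the space of $U$-coinvariants of $Y$, we have $\Pi(M)^U=\Hom_{\cH^-}(E,M)$. Under this identification $f(1)$ becomes $f(e)$, and $\cH$ acts by $(hf)(\xi)=f(\xi h)$. By Lemma~\ref{lem:free}, the $\cH^-$-module $E$ is free on $e$, so $f\mapsto f(e)$ is bijective. Finally, for $h\in\cH$ we have
$$(hf)(e)=f(eh)=f(\iota\inv(h)e)=h\,f(e).\qedhere$$
\end{proof}

Let $\pi(M)$ be the subrepresentation of $\Pi(M)$ generated by $\Pi(M)^U$. Then $\pi$ is a functor preserving inclusions, and
$$\pi(M)^U=\Pi(M)^U\cong M.$$

\subsection{Proof of Theorem~\ref{thm:refined}: conclusion}

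\begin{lemma}\label{lem:image}
Each $\pi(M)$ belongs to $\mathcal C$. Conversely, each object $V$ of $\mathcal C$ is isomorphic to $\pi(V^U)$.
\end{lemma}

\begin{proof}
For every linear form $\varphi$ on $M$, the form $f\mapsto\varphi(f(1))$ on $\pi(M)$ is $\Gamma$-invariant. If all these forms vanish on all translates of $f$, then $f=0$. Thus $\pi(M)$ is $\Gamma$-separated.

Let $V$ be an object of $\mathcal C$. Its space of coinvariants $V_\Gamma=Y\otimes_{C[G]}V$ is a left $\cH^-$-module, and we have a $G$-equivariant map
$$\eta\colon V\to\Pi(V_\Gamma),\qquad \eta(v)(y)=y\otimes v.$$
The kernel of $\eta$ is a subrepresentation that maps to zero in $V_\Gamma$. It is therefore annihilated by all $\Gamma$-invariant forms, and so it is zero.

By Lemma~\ref{lem:inv}, the submodule $\eta(V^U)$ of $\Pi(V_\Gamma)^U$ equals $\Pi(M)^U$ for some submodule $M\leq V_\Gamma$, and $M\cong V^U$. Since $V$ is generated by $V^U$, we obtain $\eta(V)=\pi(M)$.
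\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refined}]
Consider the restriction map
$$\Hom_G(\pi(M),\pi(M'))\to\Hom_\cH(M,M').$$
It is injective because $\pi(M)$ is generated by its $U$-fixed vectors, and surjective by functoriality. Together with Lemma~\ref{lem:image}, this shows that $\pi$ is an equivalence onto $\mathcal C$, with quasi-inverse $V\mapsto V^U$.

Assume that $M$ is simple, and let $V'$ be a non-zero subrepresentation of $\pi(M)$. By Lemma~\ref{lem:prop}, $V'^U$ is a non-zero submodule of $\pi(M)^U\cong M$. Hence $V'^U=\pi(M)^U$ and $V'=\pi(M)$. Conversely, a non-zero proper submodule $M'<M$ gives a non-zero proper subrepresentation $\pi(M')<\pi(M)$. The statement on admissibility follows from Lemma~\ref{lem:prop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Propositions~\ref{prop:KM} and~\ref{prop:tame}, Theorem~\ref{thm:refined} applies to $G$. An irreducible smooth representation is generated by its $U$-fixed vectors, by Lemma~\ref{lem:prop}. It thus belongs to $\mathcal C$ if and only if it has a non-zero $\Gamma$-invariant linear form.
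\end{proof}

\subsection{On characters of the Hecke algebra}\label{sec:char}

Assume now that $G$ is a complete Kac--Moody group, or a product of simply connected groups of type (Red). Then $G$ has a BN-pair of some type $(W,S)$, whose chamber stabiliser $B$ contains $U$ as a normal subgroup. A panel of type $s$ has $q_s+1$ chambers, where $q_s$ is a positive power of $p$.

The Hecke algebra of $(G,B)$ is generated by elements $T_s$ ($s\in S$). Its defining relations are the braid relations and
$$T_s^2=(q_s-1)T_s+q_s=-T_s.$$
For $I\subseteq S$, it therefore has a character given by $T_s\mapsto-1$ for $s\in I$ and $T_s\mapsto0$ for $s\notin I$. The maps $UgU/U\to BgB/B$ are bijective, so the projection $C[G/U]\to C[G/B]$ induces a homomorphism from $\cH$ to this algebra. We denote by $\chi_I$ the resulting character of $\cH$. By Theorem~\ref{thm:refined}, the representation $\pi(\chi_I)$ is irreducible and admissible. Its $U$-fixed vectors form a line, which is fixed by $B$.

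\begin{lemma}\label{lem:explicit}
Assume that $G$ is of type {\rm (KM)}, or split and simply connected. Let $J=S\smallsetminus I$. Then $\pi(\chi_I)$ is spanned by the right translates of the characteristic function $f$ of $\Gamma P_J$.
\end{lemma}

\begin{proof}
In both cases $\Lambda$ has a root group datum with $\Delta_+=G/B$. We have $f(g)=1$ if and only if $\delta^*(c_-,gc_+)\in W_J$.

If $s\in J$, then $f$ is constant on the panels of type $s$, so $T_sf=q_sf=0$. Let $s\in I$. By $(*)$, a panel of type $s$ consists of $q_s$ chambers at some codistance $w$ and one chamber at codistance $ws$, where $\ell(ws)>\ell(w)$. Since $ws\notin W_J$, the sum of $f$ over the panel is $0$ or $q_s$, and hence vanishes in $C$. Thus $T_sf=-f$.

This shows that $f$, viewed as a linear form on $E$, satisfies $f(eh)=\chi_I(h)$ for all $h\in\cH$. By Lemma~\ref{lem:inv}, so does the generator of $\pi(\chi_I)^U$ that takes the value $1$ at $1$. As $E=e\cH$, the two functions coincide.
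\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
By Lemma~\ref{lem:explicit}, the representation in question is $V=\pi(\chi_I)$ with $I=S\smallsetminus J$. Its generator $f$ is fixed by $P_J$, which is non-compact if $J$ is not spherical.

Conversely, suppose that some non-zero vector has a non-compact stabiliser $O$. By the main theorem of \cite{CM}, we may assume after translating this vector that $O$ has finite index in a standard parabolic subgroup $P$. The normal core $O_0$ of $O$ in $P$ is non-compact, and $V^{O_0}$ is non-zero and $P$-stable. By Lemma~\ref{lem:prop} this space meets the line $V^U$ non-trivially, so it contains $f$.

The stabiliser of $f$ thus contains $B$ and $O_0$. It is therefore a standard parabolic subgroup $P_K$ with $K$ non-spherical. For $s\in K$ we have $T_sf=q_sf=0$. Hence $K\subseteq J$, and $J$ is not spherical.
\end{proof}

\subsection{Supercuspidal representations}

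Let finally $G=\GG(F)$ for an arbitrary connected reductive group $\GG$, and let $C$ be algebraically closed. Let $B$ be an Iwahori subgroup, $U$ its pro-$p$ radical, and $S$ the set of simple affine reflections. The group $B/U$ is finite abelian.

Let $j\colon\tilde G\to G$ be the natural map from the group of $F$-points of the simply connected cover of the derived group. Choose a representative $n_s\in\tilde G$ of each $s\in S$, and write $T_s$ for $T_{j(n_s)}$. Let $\cH_\aff\leq\cH$ be the subalgebra generated by these elements and by the $T_b$ with $b\in B$.

We use the following three results. (The references work with right modules; one passes to left modules by the anti-automorphism $T_g\mapsto T_{g\inv}$.)
\begin{enumerate}
\item[(S1)] Every simple $\cH$-module is finite-dimensional, because $\cH$ is a finite module over its centre, which is a finitely generated algebra \cite{Vig14}.
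\item[(S2)] An irreducible admissible representation $V$ is supercuspidal if and only if $V^U$ contains a simple supersingular submodule \cite[Theorem~5.3]{OV}.
\item[(S3)] A simple $\cH$-module is supersingular if it contains an $\cH_\aff$-stable line with the following property: each irreducible component of $S$ contains elements $s,s'$ such that $T_s$ vanishes on the line and $T_{s'}$ does not. This is a special case of \cite[Theorems~6.15 and~6.18]{Vig17}.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{B}]
Take $V=\pi(M)$, and apply Theorem~\ref{thm:refined}, (S1) and (S2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $s_0\in S$ be the affine node and put $J=S\smallsetminus\{s_0\}$, so that $P_J=\GG(k\pow t)$. The group $\GG(k[t\inv])$ is generated by its root groups, since $\GG$ is simply connected and $k[t\inv]$ is Euclidean \cite[\S8]{Ste}. It is therefore the negative parabolic subgroup $\Gamma\,\GG(k)$ of $\Lambda$, and the set in the statement is $\Gamma P_J$. By Lemma~\ref{lem:explicit}, the representation is $\pi(\chi_{\{s_0\}})$. It is supercuspidal by (S3) and (S2).
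\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
An absolutely almost simple group becomes an inner form over a Galois extension whose group embeds in $\mathrm{Sym}(3)$, and inner forms split over an unramified extension. The hypothesis therefore holds if $p\geq5$.

By Proposition~\ref{prop:tame}, the group $\tilde G=\prod_i\GG_i(F_i)$ has a Birkhoff system whose subgroup $\tilde U$ is the pro-$p$ radical of an Iwahori subgroup $\tilde B$. We choose $B$ and $\tilde B$ attached to the same alcove. Every irreducible component of $S$ has at least two elements, so we can choose $I\subseteq S$ meeting each component in a non-empty proper subset. Let $\tilde V=\pi(\chi_I)$, as in Section~\ref{sec:char}. The centre of $\tilde G$ lies in $\tilde B$, so it fixes the generator of $\tilde V$ and acts trivially on $\tilde V$.

\medskip
Let $Z$ be the group of $F$-points of the maximal central torus of $\GG$. The subgroup $Q=Z\,j(\tilde G)$ is closed and cocompact in $G$, since it is the image of the $F$-points under a central isogeny \cite[\S I.2.3]{Mar}. Letting $Z$ act trivially makes $\tilde V$ an admissible representation of $Q$. The smooth induction $\Ind_Q^G\tilde V$ is non-zero, and
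$$(\Ind_Q^G\tilde V)^U\cong\bigoplus_{g\in Q\backslash G/U}\tilde V^{Q\cap\cj gU}$$
is finite-dimensional. Choose a non-zero subrepresentation whose space of $U$-fixed vectors has the least possible dimension, and let $V$ be the subrepresentation generated by that space. By Lemma~\ref{lem:prop}, $V$ is irreducible and admissible. Let $M\leq V^U$ be a simple submodule. By (S2), it suffices to show that $M$ is supersingular.

\medskip
Let $D<G$ be the stabiliser of the alcove, so that $G=j(\tilde G)D$. Conjugation by $d\in D$ lifts to an automorphism $x\mapsto\cj dx$ of $\tilde G$. This automorphism stabilises $\tilde B$ and $\tilde U$, and it permutes $S$, preserving each irreducible component. The evaluation maps $\ev_d\colon V\to\tilde V$, $f\mapsto f(d)$, have trivial common kernel as $d$ ranges over $D$. They satisfy
$$\ev_d(j(x)f)=\cj dx\cdot\ev_d(f)\qquad(x\in\tilde G).$$
In particular $\ev_d(M)$ lies in the line $\tilde V^{\tilde U}$.

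For $x\in\tilde Bs\tilde B$, the map $\tilde Ux\tilde U/\tilde U\to Uj(x)U/U$ is bijective, since both sets are identified with the chambers $s$-adjacent to the base alcove. Consequently
$$\ev_d(T_{j(x)}f)=\chi_I(T_{d(s)})\,\ev_d(f)\qquad(f\in M).$$
This has two consequences. First, the operators $T_s$ on $M$ are simultaneously diagonalisable, and each joint system of eigenvalues is of the form $\chi_{d\inv(I)}$. Second, the action of $T_{j(x)}$ on $M$ does not depend on the choice of $x\in\tilde Bs\tilde B$. For $b\in B$ we have $T_bT_sT_b\inv=T_{j(\cj b{n_s})}$, so $T_b$ and $T_s$ commute on $M$.

Since $B/U$ is abelian and $C$ is algebraically closed, $M$ contains an $\cH_\aff$-stable line. On this line, $T_s$ acts by $-1$ if $s\in d\inv(I)$ and by $0$ otherwise, for some $d\in D$. The set $d\inv(I)$ meets each component of $S$ in a non-empty proper subset. Hence $M$ is supersingular by (S3).
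\end{proof}

\end{document}
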